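\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cj}[2]{{}^{#1}#2}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
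\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}

\begin{document}

\title[Torsion, polycyclic subgroups, and Cayley graphs]{Torsion and polycyclic subgroups are determined by the Cayley graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated torsion group never shares a Cayley graph with a group containing an element of infinite order. More generally, if one lattice in a locally compact group is torsion, then all of them are. This settles the problem of whether torsion is a geometric property for groups with a common model geometry. For Cayley graphs we prove much more: if two groups have isomorphic Cayley graphs, then every polycyclic subgroup of one virtually embeds in the other, with word lengths preserved up to an additive constant. In particular, the Cayley graph determines for which $k$ the group contains $\Z^k$. The main step is a closing theorem for polycyclic subgroups of totally disconnected locally compact groups.
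\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

A basic problem in geometric group theory is to decide which algebraic properties of a finitely generated group can be read from its geometry; see \cite[Chapter~IV]{harpe00}. Many cannot be read even from the Cayley graph itself. Here and throughout, Cayley graphs are taken with respect to finite generating sets, and carry no labels or orientations. Erschler's wreath product examples \cite{dyubina00} show that the Cayley graph does not determine whether a group is virtually solvable, or virtually torsion-free. The lattices of Burger and Mozes \cite{burger00} show that it does not determine whether a group is residually finite.

For the property of being a torsion group, invariance under quasi-isometry is an old open question. The examples above suggest looking for a counterexample among groups with isomorphic Cayley graphs, or at least among lattices in a common locally compact group. We prove that there are no such counterexamples. In the case of Cayley graphs, this is the first instance of a result about all polycyclic subgroups:

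\begin{maintheorem}\label{thrm:main}
Let $\Gamma$ and $\Lambda$ be finitely generated groups with isomorphic Cayley graphs, and write $|\cdot|_\Gamma$ and $|\cdot|_\Lambda$ for the corresponding word lengths. Every polycyclic subgroup $P\le\Lambda$ has a finite index subgroup $P'$ admitting an injective homomorphism $\varphi\colon P'\to\Gamma$ such that
\[
\sup_{a\in P'}\big|\,|\varphi(a)|_\Gamma-|a|_\Lambda\,\big|<\infty\text{.}
\]
\end{maintheorem}

Nothing is assumed about $\Gamma$ and $\Lambda$ beyond finite generation, and $P$ is allowed to be distorted. Taking $P$ free abelian gives the following.

\begin{maincorollary}\label{cor:main}
Let $\Gamma$ and $\Lambda$ be finitely generated groups with isomorphic Cayley graphs. For each $k\ge1$, the group $\Gamma$ contains $\Z^k$ if and only if $\Lambda$ does. In particular, $\Gamma$ is torsion if and only if $\Lambda$ is. \qed
\end{maincorollary}

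The virtual embedding in Theorem~\ref{thrm:main} exists for any two cocompact lattices in a totally disconnected locally compact group. It can fail to exist for lattices in a connected Lie group, and it can fail to exist if $P$ is only assumed to be finitely generated and metabelian (see Subsection~\ref{ssec:limits}). The statement about torsion, however, holds with no restriction on the ambient group. Call a locally compact group \emph{periodic} if each of its elements lies in a compact subgroup. For discrete groups this means torsion.

\begin{maintheorem}\label{thrm:torsion}
Let $G$ be a locally compact group, and $H\le G$ a closed subgroup that is cocompact or has finite covolume. Then $H$ is periodic if and only if $G$ is. In particular, if one lattice in $G$ is torsion, then every lattice in $G$ is torsion.
\end{maintheorem}

Thus, if two groups act properly and cocompactly on the same proper metric space, or are connected by a finite chain of such coincidences, then either both are torsion or neither is. We stress that we do not resolve the question for arbitrary quasi-isometries (Question~\ref{quest:qi}).

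\medskip

Our results are closing theorems: an orbit that is invariant under some subgroup of the ambient group can be moved so as to become invariant under a subgroup of a given lattice. The classical model is the theorem of Mostow and of Prasad--Raghunathan on Cartan subgroups and lattices in semisimple Lie groups \cite{prasad72}. Caprace and Zadnik proved an analog for lattices in products of CAT(0) spaces \cite{caprace13}. From this tradition we take the strategy of first closing up a single regular element, and then using a finiteness argument to close up the rest. In our setting there is no curvature or algebraic structure to work with, and we use Willis's theory of totally disconnected groups instead.

Let us be specific about what is borrowed from that theory. The material on a single element in Section~\ref{sec:lines} is a form of the first step of Willis's tidying procedure \cite{willis94}, in the graph-theoretic interpretation of M\"oller \cite{moller02}. Closely related perturbation and recurrence arguments were used to study contraction groups by Caprace--Reid--Willis \cite{caprace14} and by Reid \cite{reid16}. We include full proofs there, since they are short. For polycyclic groups we quote the theorem of Shalom and Willis that they are virtually flat \cite{shalom13}, along with Willis's formula for the scale on a flat group \cite{willis04}. Two issues then remain, namely that the regular element need not commute with the rest of $P$, and that the lattice need not be virtually torsion-free. Both are dealt with in Lemma~\ref{lem:kernel}.

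\medskip

Section~\ref{sec:background} fixes terminology. We close up the orbit of a single element in Section~\ref{sec:lines}, and use this to prove Theorem~\ref{thrm:torsion} in Section~\ref{sec:torsion}. Section~\ref{sec:polycyclic} contains the closing theorem for polycyclic groups and the proof of Theorem~\ref{thrm:main}. Applications, examples, and questions are collected in Section~\ref{sec:applications}.

%-------------------------------------------------
\section{Lattices and graphs}\label{sec:background}

All locally compact groups are Hausdorff. A closed subgroup $H$ of a locally compact group $G$ is \emph{cocompact} if $H\backslash G$ is compact. It has \emph{finite covolume} if $H\backslash G$ carries a non-zero finite $G$-invariant Radon measure. Such a measure is positive on every non-empty open set. A \emph{lattice} is a discrete subgroup of finite covolume; every discrete cocompact subgroup is a lattice. Discrete subgroups are closed, so they meet compact sets in finite sets.

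\begin{definition}[Elliptic]
An element $g\in G$ is \emph{elliptic} if the closure of $\langle g\rangle$ is compact.
\end{definition}

So $G$ is periodic when all its elements are elliptic. This property passes to closed subgroups, and to images under continuous surjective homomorphisms.

For $a\in G$ and $U\le G$ we write $\cj{a}{U}=aUa^{-1}$, which is the stabilizer of the point $aU$ of $G/U$. The intersection of two compact open subgroups has finite index in each of them. If $U$ is open and $H$ is cocompact, then $H\backslash G/U$ is finite, because the $U$-orbits in the compact space $H\backslash G$ are open.

The main example to keep in mind is $G=\Aut(X)$, for $X$ a connected, locally finite graph. With the topology of pointwise convergence, this group is totally disconnected and locally compact, and its vertex stabilizers are compact and open. An automorphism is elliptic exactly when its orbits are finite. If $X$ is a Cayley graph of $\Gamma$, then $\Gamma$ acts freely and transitively on the vertices, and so is a cocompact lattice in $\Aut(X)$.

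%-------------------------------------------------
\section{Closing up a single element}\label{sec:lines}

Throughout this section, $G$ is a locally compact group that has a compact open subgroup, and $g\in G$ is fixed. For a compact open subgroup $U$ and $\ell\ge0$, set
\[
U_\ell=\bigcap_{i=0}^{\ell}\cj{g^i}{U}
\qquad\text{and}\qquad
U_\infty=\bigcap_{i\in\Z}\cj{g^i}{U}\text{.}
\]
The subgroup $U_\infty$ is compact and is normalized by $g$.

\begin{definition}[Path]
A \emph{$g$-path} in $G/U$ is a sequence of cosets $(c_i)$, indexed by an interval of $\Z$, such that each pair $(c_i,c_{i+1})$ is a $G$-translate of $(U,gU)$. The sequence $(g^iU)$ is the \emph{standard} $g$-path.
\end{definition}

The cosets that can follow $U$ in a $g$-path are the $ugU$ with $u\in U$, and there are $[U:U_1]$ of these. Hence there are exactly $[U:U_1]^\ell$ many $g$-paths $(c_0,\dots,c_\ell)$ with a given first term. The stabilizer of the standard path $(U,gU,\dots,g^\ell U)$ is $U_\ell$, so
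\begin{equation}\label{eq:upper}
[U:U_\ell]\le[U:U_1]^\ell\text{,}
\end{equation}
with equality exactly when $U$ is transitive on the $g$-paths $(c_0,\dots,c_\ell)$ with $c_0=U$.

\begin{definition}[Straight]
Call $U$ \emph{$g$-straight} if equality holds in \eqref{eq:upper} for all $\ell\ge0$.
\end{definition}

\begin{lemma}\label{lem:straight_exists}
There exists a $g$-straight compact open subgroup.
\end{lemma}

\begin{proof}
Take any compact open subgroup $V$, and let $d_m=[V_m:V_{m+1}]$. Since $V_{m+1}=V\cap\cj{g}{V_m}$, we have
\[
d_{m+1}=[V\cap\cj{g}{V_m}:V\cap\cj{g}{V_{m+1}}]\le d_m\text{.}
\]
So the positive integers $d_m$ take a constant value $d$ for all $m$ at least some $m_0$. For $U=V_{m_0}$ we have $U_\ell=V_{m_0+\ell}$, and hence $[U:U_\ell]=d^\ell$ for all $\ell$.
\end{proof}

\begin{lemma}\label{lem:paths}
If $U$ is $g$-straight, then $yU_\infty\mapsto(yg^iU)_{i\in\Z}$ is a bijection from $G/U_\infty$ to the set of bi-infinite $g$-paths.
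\end{lemma}

\begin{proof}
The stabilizer of the standard bi-infinite path is $U_\infty$, so the map is well defined and injective. Let $(c_i)_{i\in\Z}$ be any $g$-path. By straightness, $G$ is transitive on the $g$-paths of each finite length. So for each $\ell$ the set
\[
\{y\in G\mid yg^iU=c_i\text{ for all }-\ell\le i\le\ell\}
\]
is non-empty. These sets are closed, nested, and contained in the compact set $c_0$, so they have a point in common.
\end{proof}

\begin{proposition}\label{prop:closing}
Let $H\le G$ be a closed subgroup that is cocompact or has finite covolume, and let $U$ be $g$-straight. Then there exist $y\in G$, $h\in H$, and $n\ge1$ such that $y^{-1}hy\in g^nU_\infty$.
\end{proposition}

\begin{proof}
We first find $x\in G$, $h\in H$, and $n\ge1$ with
\begin{equation}\label{eq:return}
hxU=xg^nU\text{.}
\end{equation}
If $H$ is cocompact then $H\backslash G/U$ is finite, so $hg^iU=g^jU$ for some $i<j$ and $h\in H$. Take $x=g^i$ and $n=j-i$. If $H$ has finite covolume, then the images in $H\backslash G$ of the sets $Ug^i$ all have the same positive measure, so two of them meet. This gives $hu'=ug^n$ for some $h\in H$, $u,u'\in U$, and $n\ge1$. Take $x=u$; then $hxU=hu'U=xg^nU$.

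Now define $c_{kn+r}=h^kxg^rU$ for $k\in\Z$ and $0\le r<n$. By \eqref{eq:return} the same formula holds for $r=n$. Thus $(c_i)_{i\in\Z}$ is a $g$-path, and it satisfies $hc_i=c_{i+n}$ for all $i$. By Lemma~\ref{lem:paths} there is $y\in G$ with $c_i=yg^iU$ for all $i$. The element $g^{-n}y^{-1}hy$ then fixes every $g^iU$, and so lies in $U_\infty$.
\end{proof}

%-------------------------------------------------
\section{Torsion lattices}\label{sec:torsion}

To deduce Theorem~\ref{thrm:torsion} from Proposition~\ref{prop:closing}, we must show that the ambient group has a compact open subgroup. This uses some classical structure theory.

\begin{cit}\label{cit:classical}
The following hold.
\begin{enumerate}
\item (Gleason--Yamabe; see \cite{montgomery55}.) Every locally compact group has an open subgroup $O$ with a compact normal subgroup $N$ such that $O/N$ is a connected Lie group.
\item (Malcev--Iwasawa; see \cite{iwasawa49}.) Every non-compact connected Lie group has a closed subgroup isomorphic to $\R$.
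\item (Jordan--Schur; see \cite[\S36]{curtis62}.) Every torsion subgroup of $\GL_m(\C)$ is virtually abelian.
\item (Mostow; see \cite{hofmann09}.) Every closed solvable subgroup of a connected Lie group is compactly generated.
\end{enumerate}
\end{cit}

The next lemma is also classical. We derive it from the facts above for completeness.

\begin{lemma}\label{lem:lie}
Every closed periodic subgroup $H$ of a connected Lie group $L$ is compact.
\end{lemma}

\begin{proof}
The identity component $H^\circ$ is compact by Citation~\ref{cit:classical}(2), and $H/H^\circ$ is a discrete torsion group. Restricting automorphisms to the connected center and to the commutator subgroup of $H^\circ$ embeds $\Out(H^\circ)$ in the product of some $\GL_m(\Z)$ with a finite group. So $\Out(H^\circ)$ is virtually torsion-free, and the image of $H/H^\circ$ in it is finite. This means that $H^\circ C$ has finite index in $H$, where $C$ is the centralizer of $H^\circ$ in $H$. The subgroup $Z=C\cap H^\circ$ is compact, and is open and central in $C$. The quotient $C/Z$ is torsion, and it suffices to prove that it is finite.

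Decompose the complexified Lie algebra of $L$ into weight spaces $W_1,\dots,W_r$ for the adjoint action of $Z$. The group $C$ preserves each $W_j$, and $Z$ acts on each by scalars. The image of $C$ in the linear group $\prod_j\PGL(W_j)$ is therefore torsion, hence virtually abelian by Citation~\ref{cit:classical}(3). The kernel of this map has abelian image under $\Ad$, and $\ker(\Ad)$ is the center of $L$, so this kernel is metabelian. Thus $C$ has a solvable subgroup of finite index, which we may take to be closed. By Citation~\ref{cit:classical}(4), $C$ is compactly generated. So $C/Z$ is a finitely generated, virtually solvable torsion group, and such a group is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:torsion}]
If $G$ is periodic then so is its closed subgroup $H$. Conversely, suppose $H$ is periodic, and take $N\le O\le G$ as in Citation~\ref{cit:classical}(1). Since $N$ is compact, the image of $H\cap O$ in $O/N$ is closed. It is periodic, hence compact by Lemma~\ref{lem:lie}, and so $H\cap O$ is compact. The $O$-orbit of the base point in $H\backslash G$ is open and closed, and is equivariantly homeomorphic to $(H\cap O)\backslash O$. Hence the compact subgroup $H\cap O$ is cocompact or of finite covolume in $O$. Either way $O$ has finite Haar measure, so it is a compact open subgroup of $G$.

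Now let $g\in G$. Choose a $g$-straight subgroup $U$ using Lemma~\ref{lem:straight_exists}, and then $y$, $h$, and $n$ using Proposition~\ref{prop:closing}. Since $g$ normalizes $U_\infty$, we have
\[
g^{nk}\in y^{-1}h^ky\,U_\infty\qquad\text{for all }k\in\Z\text{.}
\]
As $h$ is elliptic and $U_\infty$ is compact, $\langle g^n\rangle$ has compact closure, and hence so does $\langle g\rangle$. Thus $G$ is periodic. The last statement of the theorem follows, since a lattice in $G$ is now seen to be torsion if and only if $G$ is periodic.
\end{proof}

%-------------------------------------------------
\section{Closing up a polycyclic group}\label{sec:polycyclic}

Our goal in this section is the following, from which Theorem~\ref{thrm:main} will follow quickly.

\begin{theorem}[Closing theorem]\label{thrm:closing}
Let $G$ be a totally disconnected locally compact group, $\Gamma\le G$ a cocompact lattice, and $P\le G$ a polycyclic subgroup. There exist a finite index subgroup $P'\le P$, a compact subgroup $K\le G$ normalized by $P'$, and an element $y\in G$ such that
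\[
P'\subseteq(y^{-1}\Gamma y)K\text{.}
\]
\end{theorem}

The only outside input is this:

\begin{cit}[Shalom--Willis, Willis]\label{cit:flat}
Let $P$ be a polycyclic subgroup of a totally disconnected locally compact group $G$. There exist a finite index subgroup $P_0\le P$, a compact open subgroup $U\le G$, and homomorphisms $\lambda_1,\dots,\lambda_q\colon P_0\to\R$, with $q\ge0$, such that
\begin{equation}\label{eq:flat}
\log\,[U:U\cap\cj{a}{U}]=\sum_{j=1}^q\max\{0,\lambda_j(a)\}\qquad\text{for all }a\in P_0\text{.}
\end{equation}
\end{cit}

To match this with the sources, recall that the \emph{scale} $s(a)$ is the minimum of $[\cj{a}{V}:\cj{a}{V}\cap V]$ over all compact open subgroups $V$. A subgroup is \emph{flat} if a single $U$ realizes this minimum for all of its elements. Polycyclic groups are virtually flat by \cite[Theorem~4.13]{shalom13}. On a finitely generated flat group, $s(a)=\prod_j\max\{1,\Delta_j(a)\}$ for finitely many homomorphisms $\Delta_j$ to the positive reals \cite[Section~6]{willis04}. The index in \eqref{eq:flat} is $s(a^{-1})$, so one takes $\lambda_j=-\log\Delta_j$.

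\medskip

Fix $G$, $\Gamma$, and $P$ as in Theorem~\ref{thrm:closing}. We may replace $P$ by $P_0$, and we discard any $\lambda_j$ that is identically zero. Write
\[
\iota(a)=[U:U\cap\cj{a}{U}]\text{,}\qquad
Q=\bigcap_{j=1}^q\ker(\lambda_j)\text{,}\qquad
K=\bigcap_{a\in P}\cj{a}{U}\text{.}
\]
The subgroup $K$ is compact and normalized by $P$. The subgroup $Q$ is normal in $P$, and $P/Q$ is free abelian of finite rank. For $b\in Q$ we have $\iota(b)=\iota(b^{-1})=1$, so $Q$ normalizes $U$. Being normal in $P$, it therefore normalizes $\cj{a}{U}$ for every $a\in P$.

A free abelian group is not a finite union of kernels of non-zero homomorphisms to $\R$. So we can fix $g\in P$ with $\lambda_j(g)\ne0$ for all $j$. (If $q=0$ then $Q=P$, and any $g$ will do.) This is our regular element, and the notation of Section~\ref{sec:lines} will refer to it.

\begin{lemma}[Regularity]\label{lem:regular}
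The subgroup $U$ is $g$-straight, and $U_\infty=K$.
\end{lemma}

\begin{proof}
By \eqref{eq:flat}, for $\ell\ge0$ we have $[U:U_\ell]\ge\iota(g^\ell)=\iota(g)^\ell=[U:U_1]^\ell$, which proves the first claim.

Clearly $K\le U_\infty$. For the reverse inclusion, let $a\in P$, and set $b=g^Na$ and $c=a^{-1}g^N$. Choose $N$ so large that, for every $j$, both $\lambda_j(b)$ and $\lambda_j(c)$ have the same sign as $\lambda_j(g)$. Then \eqref{eq:flat} gives $\iota(bc)=\iota(b)\iota(c)$. On the other hand,
\[
\iota(bc)\le[U:U\cap\cj{b}{U}\cap\cj{bc}{U}]
\le[U:U\cap\cj{b}{U}]\,[\cj{b}{U}:\cj{b}{U}\cap\cj{bc}{U}]=\iota(b)\iota(c)\text{.}
\]
So the first inequality is an equality, which says that $U\cap\cj{bc}{U}\le\cj{b}{U}$. Since $bc=g^{2N}$, conjugating by $g^{-N}$ yields
\[
\cj{g^{-N}}{U}\cap\cj{g^N}{U}\le\cj{a}{U}\text{.}
\]
Hence $U_\infty\le\cj{a}{U}$ for every $a\in P$.
\end{proof}

Now consider the set
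\[
\Omega=\Gamma\backslash G/K\text{.}
\]
Since $P$ normalizes $K$, it acts on $\Omega$ from the right, by $(\Gamma yK)a=\Gamma yaK$. We are looking for a finite orbit. By Lemmas~\ref{lem:paths} and~\ref{lem:regular}, we can also view $\Omega$ as the set of $\Gamma$-orbits of bi-infinite $g$-paths, and from this point of view $g$ acts by shifting indices.

\begin{lemma}[Fixed points]\label{lem:fixed}
For each $n\ge1$, the element $g^n$ has only finitely many fixed points in $\Omega$. For some $n\ge1$ it has at least one.
\end{lemma}

\begin{proof}
The $\Gamma$-orbit of a path $(c_i)$ is fixed by $g^n$ exactly when some $\gamma\in\Gamma$ satisfies $\gamma c_i=c_{i+n}$ for all $i$. In this case the path is determined by $c_0,\dots,c_n$ and $\gamma$. Since $\Gamma\backslash G/U$ is finite, we may translate by $\Gamma$ to put $c_0$ in a fixed finite set of cosets. There are then finitely many possibilities for $c_1,\dots,c_n$. The elements of $G$ taking $c_0$ to $c_n$ form a compact set, so there are also finitely many possibilities for $\gamma$. This proves the first claim.

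For the second, Proposition~\ref{prop:closing} provides $y\in G$, $\gamma\in\Gamma$, and $n\ge1$ with $y^{-1}\gamma y\in g^nK$. Then $\Gamma yg^nK=\Gamma yK$.
\end{proof}

If $P$ is abelian, it permutes the fixed points of $g^n$ and we are done. The next lemma lets us argue in the same way in general.

\begin{lemma}[Large kernel]\label{lem:kernel}
A finite index subgroup of $Q$ acts trivially on $\Omega$.
\end{lemma}

\begin{proof}
The group $Q$ normalizes $U_1=U\cap\cj{g}{U}$, so it acts from the right on the finite set $\Gamma\backslash G/U_1$. Choose $m\ge1$ such that the $m$th power of every element of $Q$ acts trivially on this set. Next, the finite groups $\Gamma\cap\cj{x}{U}$ for $x\in G$ fall into finitely many $\Gamma$-conjugacy classes, because $\Gamma\backslash G/U$ is finite. Let $t$ be an upper bound on their orders, and set $e=(t!)^2$. We claim that $b^{me}$ acts trivially on $\Omega$ for every $b\in Q$. This will suffice, since the quotient of $Q$ by the normal subgroup generated by these powers is polycyclic and torsion, hence finite.

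Fix $b\in Q$ and $y\in G$, and write $\beta=b^m$ and $\Gamma'=y^{-1}\Gamma y$. For each $i\in\Z$, the element $g^{-i}\beta g^i$ is the $m$th power of an element of $Q$, so it fixes $\Gamma yg^iU_1$. That is, $\Gamma y\beta g^iU_1=\Gamma yg^iU_1$. Hence there exists
\[
\delta_i\in\Gamma'\cap\beta\big(\cj{g^i}{U}\cap\cj{g^{i+1}}{U}\big)\text{.}
\]
The elements $\delta_i$ may depend on $i$, but we will see that their $e$th powers do not.

Let $F_i=\Gamma'\cap\cj{g^i}{U}$, a group of order at most $t$. Both $\delta_{i-1}$ and $\delta_i$ lie in $\Gamma'$ and in the coset $\beta\,\cj{g^i}{U}$, so $\delta_i\in\delta_{i-1}F_i$. Since $\beta$ normalizes $\cj{g^i}{U}$, the element $\delta_{i-1}$ normalizes $F_i$. It follows that
\[
\delta_i^{\,t!}=\delta_{i-1}^{\,t!}f\qquad\text{for some }f\in F_i\text{.}
\]
Any permutation of $F_i$ has order dividing $t!$, so $\delta_{i-1}^{\,t!}$ commutes with $f$. Also $f^{t!}=1$. Raising both sides to the power $t!$, we get $\delta_i^e=\delta_{i-1}^e$.

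Let $\delta\in\Gamma'$ be the common value of the $\delta_i^e$. Using again that $\beta$ normalizes $\cj{g^i}{U}$, we have $\delta\in\beta^e\,\cj{g^i}{U}$ for every $i$. So $\delta\in\beta^eU_\infty=\beta^eK$ by Lemma~\ref{lem:regular}. Therefore $\Gamma y\beta^eK=\Gamma y\delta K=\Gamma yK$. As $y$ was arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:closing}]
Let $\overline P$ be the image of $P$ in $\Sym(\Omega)$. Since $[P,P]\le Q$, Lemma~\ref{lem:kernel} shows that $\overline P$ has finite commutator subgroup. So every conjugacy class in $\overline P$ is finite, and as $\overline P$ is finitely generated, its center has finite index. Thus $g^r$ has central image in $\overline P$ for some $r\ge1$.

By Lemma~\ref{lem:fixed} we can choose $n\ge1$ such that the fixed set of $g^{nr}$ in $\Omega$ is finite and non-empty. This set is $P$-invariant, so any point $\Gamma yK$ in it has a stabilizer $P'$ of finite index in $P$. For $a\in P'$ we have $ya\in\Gamma yK$, that is, $a\in(y^{-1}\Gamma y)K$.
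\end{proof}

When $P$ is discrete, the conclusion can be upgraded to an embedding.

\begin{corollary}\label{cor:embedding}
Let $G$ be a totally disconnected locally compact group, $\Gamma\le G$ a cocompact lattice, and $P\le G$ a discrete polycyclic subgroup. There exist a finite index subgroup $P'\le P$, an injective homomorphism $\varphi\colon P'\to\Gamma$, a compact subgroup $K\le G$, and $y\in G$ such that
\[
\varphi(a)y\in yaK\qquad\text{for all }a\in P'\text{.}
\]
\end{corollary}

\begin{proof}
Let $P_1\le P$, $K$, and $y$ be given by Theorem~\ref{thrm:closing}. Polycyclic groups are virtually torsion-free, so we may assume $P_1$ is torsion-free. Then the finite group $P_1\cap K$ is trivial, and we have a homomorphism $\pi\colon P_1K\to P_1$ with kernel $K$ that is the identity on $P_1$.

Let $\Delta=(y^{-1}\Gamma y)\cap P_1K$. By Theorem~\ref{thrm:closing}, $\pi$ maps $\Delta$ onto $P_1$. The kernel $\Delta\cap K$ is finite, and its centralizer in $\Delta$ is a polycyclic subgroup of finite index. Hence $\Delta$ has a torsion-free subgroup $\Delta'$ of finite index, and $\pi$ maps $\Delta'$ isomorphically onto a finite index subgroup $P'$ of $P_1$. The inverse $\theta\colon P'\to\Delta'$ satisfies $\theta(a)\in aK$, and we take $\varphi(a)=y\theta(a)y^{-1}$.
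\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Identify the two Cayley graphs with a single graph $X$, in such a way that both identity elements correspond to the same vertex $o$. Then $\Gamma$ and $\Lambda$ are cocompact lattices in $G=\Aut(X)$, and in either group the word length of an element is the distance it moves $o$. Apply Corollary~\ref{cor:embedding} to $P\le\Lambda$, and let $D$ be the diameter of the finite set $Ko$. For every $a\in P'$ we have
\begin{equation}\label{eq:shadow}
d(\varphi(a)yo,\,yao)\le D\text{.}
\end{equation}
Thus $d(yo,\varphi(a)yo)$ is within $D$ of $d(yo,yao)=|a|_\Lambda$. It is also within $2d(o,yo)$ of $d(o,\varphi(a)o)=|\varphi(a)|_\Gamma$, so the two word lengths differ by at most $D+2d(o,yo)$.
\end{proof}

\begin{remark}
By \eqref{eq:shadow}, an orbit of $\varphi(P')$ is at finite Hausdorff distance from the image of an orbit of $P'$ under an automorphism of $X$. So the two subgroups sit in the graph in the same way. For example, the Cayley graph determines whether the group has a distorted infinite cyclic subgroup, whether it has a Morse element, and whether it has an undistorted copy of $\Z^k$.
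\end{remark}

%-------------------------------------------------
\section{Applications and examples}\label{sec:applications}

\subsection{Model geometries of torsion groups}\label{ssec:models}

Following Cornulier \cite{cornulier15}, call two locally compact groups \emph{commable} if they are connected by a finite chain of continuous proper homomorphisms with cocompact image, with the arrows pointing in either direction. Two groups acting properly and cocompactly by isometries on the same proper metric space are commable, via the isometry group of the space.

\begin{corollary}\label{cor:commable}
Being periodic is a commability invariant. In particular, a discrete group commable to a discrete torsion group is torsion.
\end{corollary}

\begin{proof}
Let $f\colon H\to G$ be continuous and proper with cocompact image. By properness, $f(H)$ is closed, and $h\in H$ is elliptic if and only if $f(h)$ is. Now apply Theorem~\ref{thrm:torsion} to $f(H)\le G$.
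\end{proof}

Our next application concerns a notion from the study of self-avoiding walks. A \emph{graph height function} on a connected, locally finite graph $X$ is an integer-valued function $\eta$ on the vertices with the following two properties. First, every vertex has neighbors with larger and with smaller values of $\eta$. Second, the differences $\eta(v)-\eta(w)$ are invariant under some subgroup $A\le\Aut(X)$ with finitely many orbits of vertices. Grimmett and Li proved that the standard Cayley graph of the Grigorchuk group has no graph height function \cite{grimmett17}. This does not follow merely from the Grigorchuk group having no virtual surjection to $\Z$, since $A$ can be any subgroup of $\Aut(X)$ with finitely many orbits. We can now treat all torsion groups and all generating sets.

\begin{corollary}
Let $X$ be a Cayley graph of a finitely generated torsion group. Then every automorphism of $X$ has finite orbits, and $X$ has no graph height function.
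\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thrm:torsion} for $G=\Aut(X)$. Given $\eta$ and $A$ as above and a vertex $o$, the map $\alpha\mapsto\eta(\alpha o)-\eta(o)$ is a homomorphism $A\to\Z$, independent of $o$. It is non-trivial, since $\eta$ is unbounded and $A$ has finitely many orbits. An element outside its kernel has infinite orbits, contradicting the first claim.
\end{proof}

\subsection{Closing flats}\label{ssec:flats}

The flat closing problem asks when a group acting properly and cocompactly on a space containing a $k$-dimensional flat must contain $\Z^k$. For groups of automorphisms of a locally finite graph or complex, Corollary~\ref{cor:embedding} shows that the answer depends only on the space.

\begin{corollary}\label{cor:flats}
Let $X$ be a connected, locally finite graph, and $\Gamma\le\Aut(X)$ a cocompact lattice. Then $\Gamma$ contains $\Z^k$ if and only if $\Z^k$ acts freely on the vertices of $X$ by automorphisms. In particular, $\Gamma$ contains $\Z^k$ whenever $X$ is a Cartesian product of $k$ graphs, each having an automorphism with an infinite orbit.
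\end{corollary}

\begin{proof}
A copy of $\Z^k$ in $\Aut(X)$ is discrete if and only if it acts freely on the vertices, so the first claim follows from Corollary~\ref{cor:embedding}. An automorphism of a connected, locally finite graph that has one infinite orbit has only infinite orbits. So in the product case, the given automorphisms of the factors generate a copy of $\Z^k$ acting freely.
\end{proof}

The last statement is a counterpart of the theorem of Caprace and Zadnik \cite{caprace13}, with no curvature hypothesis on the factors.

\subsection{Limits of the results}\label{ssec:limits}

Passing to a finite index subgroup in Theorem~\ref{thrm:main} is necessary, since $\Z$ and the infinite dihedral group share a Cayley graph.

The word ``polycyclic'' cannot be replaced by ``finitely generated metabelian''. The groups $(\Z/4)\wr\Z$ and $(\Z/2\times\Z/2)\wr\Z$ have isomorphic Cayley graphs, with respect to the generating sets consisting of the shift and all non-trivial lamps at the origin. Every finite index subgroup of the first group has elements of order $4$, and the second group has none.

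Total disconnectedness is needed in Corollary~\ref{cor:embedding}. The groups $\Z^2\rtimes_A\Z$, for $A\in\SL_2(\Z)$ of trace greater than $2$, are all cocompact lattices in the Lie group $\mathrm{Sol}$. A virtual embedding of one into another has finite index image, by comparing Hirsch lengths. This forces some non-zero powers of the two matrices to be conjugate over the rationals, which is impossible when their eigenvalues generate different quadratic fields.

In particular, this last example shows that the existence of virtual embeddings of polycyclic subgroups does not extend to quasi-isometric groups. For torsion, the general problem is still open:

\begin{question}\label{quest:qi}
Can a finitely generated torsion group be quasi-isometric to a finitely generated group containing an element of infinite order?
\end{question}

By Corollary~\ref{cor:commable}, the two groups in any such example would be quasi-isometric without being commable.

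\end{document}
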